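\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\hub}{hub}

\title{Sampling a Correlated Equilibrium Is as Hard as\\ Finding a Nash Equilibrium in Polyhedral Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

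\begin{document}
\maketitle

\begin{abstract}
The Ellipsoid Against Hope algorithm computes correlated equilibria of succinct games in which each player has polynomially many actions. In polyhedral games, where there can be exponentially many, it extends to linear and other low-dimensional families of deviations. Recent work shows that with unrestricted deviations it is PPAD-hard to find a correlated equilibrium of small support. However, a mediator does not have to write its distribution down. It only has to sample from it.

In this paper, we show that sampling is just as hard. From any instance of a problem in PPAD we construct a two-player polyhedral game in which \emph{every} correlated equilibrium, exact or exponentially accurate, is concentrated on strategies that encode a solution. Hence one sample solves the instance, whatever the support or representation of the equilibrium. For problems in CLS, the two players can be given the same utility function. In both general-sum and identical-interest polyhedral games, an efficient mediator therefore exists if and only if Nash equilibria can be found in randomized polynomial time.

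The proof uses the mediator's randomness as a search procedure. We run many copies of a fixed-point problem at widely separated speeds. A mediator that solves none of them is forced to guess every bit string with positive probability, and a still slower variable records the best guess.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In a correlated equilibrium (CE) \citep{Aumann74}, a mediator draws a strategy profile at random and privately tells each player its own component, and no player gains by disobeying. Much of the computational appeal of this concept comes from the contrast with Nash equilibrium, which is PPAD-complete \citep{DGP09,CDT09}. \citet{PR08} made the contrast precise for succinct games. Since a joint distribution is an exponentially large object, they asked for a \emph{polynomial correlated equilibrium scheme}: an efficient randomized algorithm whose output is distributed according to a CE. Their Ellipsoid Against Hope algorithm, refined by \citet{JLB15}, provides one when expected utilities are easy to evaluate and each player has polynomially many actions.

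The last condition fails in most games with sequential or combinatorial decisions. \citet{FP24} studied such games through the model of \emph{polyhedral games}, in which strategy sets are polytopes and utilities are multilinear. They computed exact equilibria against linear deviations, and asked how far the approach extends to nonlinear deviations and to Markov games. Running time polynomial in $\log(1/\epsilon)$ has since been obtained for families of deviations of polynomial dimension \citep{Zhang25}. For unrestricted deviations, \citet{ADF26b} recently proved that computing an approximate CE is PPAD-complete, through a problem whose solutions have polynomially bounded support.

Hardness under a bound on the support does not in general rule out an efficient mediator. For example, in finite-horizon Markov games it is hard to find a coarse correlated equilibrium that is a short mixture of product policies \citep{FGK23}, although backward induction gives one that is easy to sample. This leaves the original question of Papadimitriou and Roughgarden:
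\begin{quote}\itshape\centering
Can a mediator sample a correlated equilibrium of a polyhedral game in polynomial time, if it may use any distribution at all?
\end{quote}
We show that it can do so only if it can also find Nash equilibria.

\subsection{Contributions}

Our main result is a statement about all correlated equilibria of a game, with no computational restriction on the mediator.

\begin{theorem}\label{thm:main}
Fix a search problem in PPAD. Given an instance and a rational $\delta\in(0,1)$ in binary, one can construct in deterministic polynomial time a two-player polyhedral game with utilities in $[-1,1]$, a rational $\epsilon>0$, and a polynomial-time decoder, with the following property. In every $\epsilon$-correlated equilibrium, the decoder maps the strategy recommended to the second player to a solution of the instance with probability at least $1-\delta$.

If the problem is in CLS, the two players can be given the same utility function.
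\end{theorem}

The strategy polytopes have explicit descriptions by linear inequalities: each player controls a private finite-horizon Markov decision process. We obtain the following results.
\begin{enumerate}
\item Two-player polyhedral games have a polynomial CE scheme if and only if PPAD can be solved in randomized polynomial time (Corollary~\ref{cor:scheme}).
\item Two-player identical-interest polyhedral games have one if and only if CLS can be solved in randomized polynomial time. The hardness extends to two-player congestion games on acyclic networks with chance nodes (Corollary~\ref{cor:routing}). To our knowledge, CLS-hardness of CE in these games was not known even when the equilibrium must be listed explicitly.
\item The PPAD part of Theorem~\ref{thm:main} also holds for two-player concave quadratic games on cubes (Theorem~\ref{thm:quadratic}), and hence for two-action Bayesian games with independent uniform payoff shocks.
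\end{enumerate}

The construction starts from a game in which one player copies the other, while the other takes a small step along a vector field $R$ whose zeros are hard to find. A mediator can avoid the zeros by randomizing over points at which the values of $R$ cancel on average. We make $n$ copies of this game, each with a much larger step than the one before. The players then agree on the earlier copies so accurately that $R$ must cancel in each copy \emph{conditionally on all earlier copies}. A mediator that avoids the zeros must therefore make a fresh random choice in every copy.

We read these choices as bits, and show that every $n$-bit string is produced with probability at least $2^{-\poly}$. This includes the strings that describe approximate zeros of $R$. Finally, we add one scalar variable that moves more slowly than all the copies. It responds even to such rare events, and settles at the largest valid string. Either one of the copies or this variable then displays a solution.

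The result has two limits. The accuracy $\epsilon$ is exponentially small, so it concerns exact and high-precision equilibria, which is the regime of the Ellipsoid Against Hope. Also, our sequential games are given as acyclic graphs. We do not prove hardness of sampling for explicitly listed game trees.

\subsection{Related work}

Earlier results on CEs with exponentially many actions fall into three groups.
\begin{itemize}
\item \emph{Restricted deviations.} High-precision algorithms are known for extensive-form correlated equilibria \citep{HvS08}, for linear deviations \citep{FP24,DFFPS25}, and for deviations of polynomial dimension \citep{Zhang25}.
\item \emph{Low precision.} \citet{DDFG24} and \citet{PengR24} compute $\epsilon$-CEs in polynomial time for each constant $\epsilon$. \citet{DFGSZ24} show that swap-regret minimization against an adversary needs exponentially many rounds at inverse-polynomial accuracy. That bound does not apply to a mediator who knows the game.
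\item \emph{Hardness.} \citet{ADF26a} reduce the computation of fixed points of contractions to CEs of concave quadratic games. \citet{ADF26b} prove PPAD-completeness for polytope games by way of fixed sets with a prescribed polynomial support bound. \citet{CHPS26} place the problem for extensive-form games in PPAD, and prove hardness for CEs with quadratically bounded support.
\end{itemize}
The closest result is that of \citet{ADF26b}. It is stronger than ours in precision, since their fixed-set problem is hard at inverse-polynomial accuracy. Ours removes every restriction on the distribution, and covers identical-interest games.

\paragraph{Relationship with earlier techniques.}
Imitation games as encodings of fixed points are due to \citet{MT05}. Our variance bound is of the kind used in agreement theorems \citep{Aumann76,Aaronson05}. The hierarchy of speeds is inspired by the multi-scale algorithms and lower bounds for swap regret cited above, and the randomness it forces resembles a source of \citet{SV86}. To build the games we use three known devices: approximating a parabola by repeated folding \citep{BTN01,Yarotsky17}, extracting bits at several shifted points \citep{DGP09,CDT09}, and using geometrically decreasing weights so that one part of a potential barely affects another \citep{FGHS24}. The new ingredient is the argument of Section~\ref{sec:framework}, which converts forced randomness into exhaustive search.

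\section{Preliminaries}

We write $\|\cdot\|$ for the maximum norm, and Lipschitz constants refer to this norm. Let $t_+=\max(t,0)$. The maps $\sat$, $\clip$ and $\clip_2$ project each coordinate onto $[0,1]$, $[-1,1]$ and $[-2,2]$, respectively. The Huber function is $\hub(t)=t^2/2$ for $|t|\le1$ and $\hub(t)=|t|-1/2$ otherwise. Its derivative is $\clip$.

\subsection{Circuits and decision graphs}

A \emph{linear circuit} computes a function from affine functions of its input, using maxima and rational linear combinations. It is a \emph{convex circuit} if these combinations have nonnegative coefficients. The size of a circuit includes the bit length of its coefficients, so a circuit of polynomial size has Lipschitz constant at most $2^{\poly}$.

We call a function \emph{realizable} on a set if, for every $\xi>0$, a convex circuit that is within $\xi$ of it on that set can be constructed in time polynomial in the instance size and $\log(1/\xi)$. Nonnegative rational combinations of realizable functions are realizable.

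\begin{lemma}\label{lem:circuits}
\begin{enumerate}
\item[(a)] From a linear circuit for $g$ one can compute in polynomial time convex circuits $P,Q$ with $g=P-Q$.
\item[(b)] If $P$ and $Q$ are realizable on a set, then so is $\hub(P-Q)+P+Q$.
\end{enumerate}
\end{lemma}

If $t$ is affine, taking $P=t/2$ and $Q=-t/2$ shows that $\hub(t)$ is realizable on the whole space. By rescaling, $t^2$ is realizable on bounded boxes. So is $t_+^2$, because
\begin{equation}\label{eq:half}
\tfrac12t_+^2=\hub(t-1)+t-\tfrac12\qquad(t\le2).
\end{equation}

A \emph{decision graph} is a rooted acyclic directed graph with decision nodes, chance nodes having rational transition probabilities, and terminal nodes. A strategy is a unit flow from the root that splits at each chance node in the prescribed proportions. The strategies form a polytope whose vertices are the flows of deterministic policies. We write $p(a)$ for the probability that strategy $p$ reaches terminal $a$. If the terminals carry labels $x_a$, we write $x(p)=\sum_ap(a)x_a$.

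\begin{lemma}\label{lem:graph}
From a convex circuit for $H$ one can compute in polynomial time a decision graph with terminal labels $(x_a,c_a)$ such that
\[
H(v)=\max_p\ \langle x(p),v\rangle+c(p)\qquad\text{for all }v.
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:proofs}.

\subsection{Game theory definitions}

A two-player \emph{polyhedral game} consists of polytopes $\cA_1,\cA_2$, given by rational inequalities, and bilinear utilities $u_1,u_2$. It has \emph{identical interests} if $u_1=u_2$. In our games each $\cA_i$ comes from a decision graph, and utilities depend on the two terminals reached. Since $\sum_ap(a)=1$, terms that are affine in a single strategy can be written bilinearly.

\begin{definition}[Correlated equilibrium]
A Borel probability distribution $\mu$ on $\cA_1\times\cA_2$ is an \emph{$\epsilon$-CE} if, for each player $i$ and each measurable $\phi:\cA_i\to\cA_i$,
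\[
\Ex_{p\sim\mu}\bigl[u_i(\phi(p_i),p_{-i})-u_i(p)\bigr]\le\epsilon.
\]
\end{definition}

The standard definition also requires $\mu$ to be supported on vertices. Omitting this requirement only strengthens our hardness results. We will use a single consequence of the definition: the regret of $p_i$ against the belief $\Ex[p_{-i}\mid p_i]$ has expectation at most $\epsilon$.

\begin{definition}[Polynomial CE scheme]
A \emph{polynomial CE scheme} is a randomized algorithm that receives a game with utilities in $[-1,1]$ and $\epsilon>0$, runs in time polynomial in the size of the game and $\log(1/\epsilon)$, and outputs a pair of vertices whose distribution is an $\epsilon$-CE.
\end{definition}

\subsection{The hard problem}\label{sec:hard}

An \emph{affine variational inequality} is given by a rational map $F(z)=Mz+q$ on $\bbR^d$ and a rational $\alpha\in(0,1]$. A solution is a point $z\in[-1,1]^d$ such that, for all $j$,
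\begin{equation}\label{eq:vi}
z_j<1\ \Rightarrow\ F_j(z)\le\alpha,\qquad z_j>-1\ \Rightarrow\ F_j(z)\ge-\alpha.
\end{equation}
This problem is PPAD-hard, because it includes well-supported Nash equilibria of two-action polymatrix games \citep{DFHM22}. For symmetric $M$ it asks for an approximate KKT point of a quadratic program over a box, which is CLS-hard \citep{FGHS24}. It suffices to prove Theorem~\ref{thm:main} for these two problems.

We first remove the boundary conditions. Scale $F$ and $\alpha$ so that $\sum_k|M_{jk}|+|q_j|\le1/2$ for all $j$, and set
\[
Z=[-2,2]^d,\qquad R(z)=\tfrac{\alpha}{4}F(z)-\tfrac12(z-\clip z),\qquad\rho=\alpha^2/24.
\]

\begin{lemma}\label{lem:R}
The map $R$ is $1$-Lipschitz, satisfies $\|R\|\le1$ on $Z$, and has a zero in $Z$. If $z\in Z$ and $0\le t\le1/2$, then $z+tR(z)\in Z$. If $z\in Z$ and $\|R(z)\|\le3\rho$, then $\clip z$ satisfies \eqref{eq:vi}.
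\end{lemma}

The proof is in Appendix~\ref{app:proofs}. If $M$ is symmetric, then $R=\nabla f$ for
\[
f(z)=\tfrac{\alpha}{4}\bigl(\tfrac12z^\top Mz+q^\top z\bigr)-\tfrac12\sum_j\bigl(\tfrac12z_j^2-\hub(z_j)\bigr).
\]
If $M$ is not symmetric, we set $f=0$. In both cases $|f|\le2d$ on $Z$.

\section{A framework for turning correlation into exhaustive search}\label{sec:framework}

In this section we construct a map $G$ and prove a probabilistic statement about it (Theorem~\ref{thm:framework}). Games enter only in Section~\ref{sec:games}.

Encode the points of a regular grid in $Z$ of mesh at most $\rho$ by $n$-bit strings, where $n$ is polynomial in the input size. Let $\cS$ be the set of strings whose point satisfies $\|R\|\le3\rho$. By Lemma~\ref{lem:R}, $\cS$ is nonempty and each of its elements gives a solution. Membership in $\cS$ is decidable in polynomial time.

For a bit string $c$, write $[c]=\sum_i2^{-i}c_i$. Let $c^*$ maximize $[c]$ over $\cS$, and put $s^*=[c^*]$. The string $c^*$ appears only in the analysis. We use the parameters
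\begin{equation}\label{eq:params}
\beta=\frac{2^{-(n+1)d}}{d},\qquad B=\frac{4d}{\beta\rho},\qquad\gamma=\frac{\delta}{12B^n},\qquad\Delta=2^{-n-3},\qquad\kappa=\gamma\Delta^2.
\end{equation}
All of them have polynomial bit length.

\subsection{Reading a guess from the mediator's choices}

If a random vector has mean zero, its inner product with a fixed direction takes both signs, unless it vanishes identically. We want to use this sign as a bit. The mediator could make any one direction useless, so we assign a different direction to each prefix of the guess. For a string $c$ of length less than $n$, let
\[
a(c)=(1,[c],[c]^2,\dots,[c]^{d-1}),
\]
and for $b\in\{0,1\}$ let
\[
\psi_{cb}(z)=(-1)^b\langle a(c),R(z)\rangle+\beta\|R(z)\|.
\]
Each $\psi_{cb}$ is $2d$-Lipschitz and is at most $2d$ on $Z$. Given $z=(z^1,\dots,z^n)\in Z^n$, let $\cL_0(z)$ contain the empty string, and define
\[
\cL_\ell(z)=\{cb:\ c\in\cL_{\ell-1}(z),\ b\in\{0,1\},\ \psi_{cb}(z^\ell)>0\}.
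\]

\begin{lemma}[Short lists]\label{lem:list}
For every $z$ and $\ell\le n$, we have $|\cL_\ell(z)|\le1+\ell(d-1)$.
\end{lemma}
\begin{proof}
Consider the polynomial $P(t)=\sum_jR_j(z^\ell)t^{j-1}$. If both extensions of a prefix $c$ belong to $\cL_\ell(z)$, then $|P([c])|<\beta\|R(z^\ell)\|$. Suppose this holds for $d$ prefixes of length $\ell-1$. Their values $[c]$ lie in $[0,1]$ and are at least $2^{-n}$ apart. The Lagrange basis polynomials for these points have coefficients of magnitude at most $2^{(n+1)(d-1)}$. Interpolating $P$ gives
\[
\|R(z^\ell)\|<d\,2^{(n+1)(d-1)}\beta\,\|R(z^\ell)\|\le\|R(z^\ell)\|,
\]
a contradiction. Thus the list grows by at most $d-1$ at each step.
\end{proof}

For rational $z$ we can therefore compute in polynomial time
\[
\mathrm{Best}(z)=\max\bigl(\{0\}\cup\{[c]:c\in\cL_n(z)\cap\cS\}\bigr)\le s^*.
\]
We need a continuous substitute for this function. Abbreviate $\psi_\ell=\psi_{c_1^*\cdots c_\ell^*}$.

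\begin{lemma}[Score circuit]\label{lem:score}
One can construct in polynomial time a linear circuit $s:\bbR^{nd}\to[0,s^*]$ such that $s(z)=s^*$ whenever $z\in Z^n$ and $\psi_\ell(z^\ell)>\gamma$ for all $\ell$.
\end{lemma}
\begin{proof}
Choose an integer $b$ with $8\cdot2^{-b}\le\gamma/(2d)$. Take a Boolean circuit that reads a vector $\hat u$ of $nd$ binary fractions with $b$ bits each, and outputs the $n$ bits of $\mathrm{Best}(8\hat u-2\cdot\one)$. It outputs zero if this point is outside $Z^n$. Replace its AND, OR and NOT gates by $\min$, $\max$ and $t\mapsto1-t$. The resulting map is $1$-Lipschitz.

Let $\sigma=2^{-b}/(nd+1)$. To extract approximate bits from a number $u_0$, compute
\[
e_i=\sat\bigl((u_{i-1}-2^{-i})/\sigma\bigr),\qquad u_i=u_{i-1}-2^{-i}e_i\qquad(i=1,\dots,b).
\]
For $u_0\in[0,1)$, these are its true first $b$ bits unless $u_0\bmod2^{-b}\in[0,\sigma)$.

For each $k=0,\dots,nd$, apply this procedure to all the numbers $(z_j+2)/8+k\sigma$ and feed the results to the converted Boolean circuit. Let $v_k=\sum_i2^{-i}o_i$, where $o_i$ are its outputs. Let $\chi_k$ be the largest value of $\min(e,1-e)$ among its input bits $e$. Rounding these inputs shows that $v_k\le s^*+\chi_k$. Hence
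\[
s(z)=\max\bigl(0,\ \max_k(v_k-\chi_k)\bigr)
\]
always lies in $[0,s^*]$.

Now let $z$ satisfy the hypothesis. Each of its $nd$ coordinates spoils bit extraction for at most one $k$. So for some $k$ we have $\chi_k=0$ and $v_k=\mathrm{Best}(\hat z)$, where $\hat z\in Z^n$ and $\|\hat z-z\|\le\gamma/(2d)$. Then $\psi_\ell(\hat z^\ell)>0$ for all $\ell$. Thus $c^*\in\cL_n(\hat z)$ and $v_k=s^*$.
\end{proof}

\subsection{The framework}

The state space is $\cZ=[-2,2]\times Z^n$, of dimension $N=1+nd$. A state $m=(m^0,m^1,\dots,m^n)$ consists of \emph{blocks}: a scalar register $m^0$, and $n$ copies of the hard problem.

For $0\le\ell\le n$, set
\[
h_\ell(m)=\min_{k>\ell}\|R(m^k)\|,\qquad\rho_\ell=(2-\ell/n)\rho,\qquad E_\ell=\{m\in\cZ:h_\ell(m)>\rho_\ell\},
\]
with the convention $h_n=1$. Informally, $E_\ell$ says that no copy after the $\ell$th is solved. We stop a copy from moving once a later one is solved. For $\ell\ge1$, let $k_\ell(m)$ be the affine function of $h_\ell(m)$ that equals $-(2d+1)$ when $h_\ell=\rho_\ell$ and $2d+1$ when $h_\ell=\rho_{\ell-1}$. Define
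\[
\lambda_\ell(m)=\tfrac12+\tfrac12\clip\bigl(f(m^\ell)+k_\ell(m)\bigr)\in[0,1].
\]
The term $f(m^\ell)$ matters only for the identical-interest construction. Since $|f|\le2d$ and $h_\ell\ge h_{\ell-1}$ on $\cZ$,
\begin{equation}\label{eq:lambda}
\lambda_\ell=1\text{ and }\|R(m^\ell)\|>\rho\quad\text{on }E_{\ell-1},\qquad\lambda_\ell=0\quad\text{on }\cZ\setminus E_\ell.
\end{equation}

Writing $s(m)=s(m^1,\dots,m^n)$, define a vector field $D$ by
\[
D^0(m)=(s(m)-m^0)_+-\kappa m^0,\qquad D^\ell(m)=\lambda_\ell(m)R(m^\ell)\quad(\ell\ge1).
\]
On $\cZ$ we have $|D^0|\le4$ and $\|D^\ell\|\le1$ for $\ell\ge1$. For parameters $0<\theta\le1/2$ and $0<\eta\le\theta^2$, give block $\ell$ the speed $\eta_\ell=\theta^{2(n-\ell)}\eta$, and let
\[
G^\ell(m)=m^\ell+\eta_\ell D^\ell(m).
\]
The map $G$ sends $\cZ$ into itself. For the copies this follows from Lemma~\ref{lem:R}. For the register, the step has length at most $1$, is nonpositive when $m^0\ge1$, and is nonnegative when $m^0\le0$. Note that $D$ does not depend on $\theta$ or $\eta$.

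\begin{definition}[Tracking]\label{def:track}
Let $\cF_1,\cF_2$ be $\sigma$-fields, let $y$ be an $\cF_2$-measurable random point of $\cZ$, and let $m=\Ex[y\mid\cF_1]$. We say that $y$ \emph{tracks} $G$ if, for each block $\ell$ and each coordinate $j$ in that block,
\[
\Ex\bigl|y_j-\Ex[G_j(m)\mid\cF_2]\bigr|\le\theta\eta_\ell.
\]
\end{definition}

In our games $\cF_i$ is generated by the recommendation of player $i$. Player~1 applies $G$ to its belief $m$, and player~2 predicts the result.

\begin{theorem}\label{thm:framework}
One can compute in polynomial time a rational $\theta_0>0$ such that the following holds for all $\theta\le\theta_0$ and $\eta\le\theta^2$. If $y$ tracks $G$, then with probability at least $1-\delta$,
\begin{equation}\label{eq:success}
\|R(y^\ell)\|\le3\rho\ \text{ for some }\ell\ge1,\qquad\text{or}\qquad|y^0-s^*|<2^{-n-1}.
\end{equation}
\end{theorem}

In the first case $\clip y^\ell$ is a solution. In the second, rounding $y^0$ reveals $c^*$. So a decoder only needs to test $n+1$ candidates.

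The proof rests on the following lemma. It says that $y$ and $m$ nearly agree, and that each copy is balanced conditionally on the slower blocks.

\begin{lemma}[Conditional balance]\label{lem:balance}
Suppose that $y$ tracks $G$.
\begin{enumerate}
\item[(a)] For $j$ in block $\ell$, we have $\Ex(y_j-m_j)^2\le9\eta_\ell$.
\item[(b)] Let $\ell\ge1$ and $\Lambda\ge1$. If $w:\cZ\to[0,1]$ is $\Lambda$-Lipschitz and depends only on blocks $0,\dots,\ell-1$, then
$\|\Ex[w(m)D^\ell(m)]\|\le13\Lambda N\theta$.
\item[(c)] If $g:[-2,2]\to[-3,3]$ is nondecreasing and $1$-Lipschitz, then $\Ex[g(m^0)D^0(m)]\ge-15\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a bounded measurable function on $\cZ$, and let $j$ be in block $\ell$. Since $g(m)$ is $\cF_1$-measurable, $\Ex[g(m)(y_j-m_j)]=0$. Since $g(y)$ is $\cF_2$-measurable, tracking gives $|\Ex[g(y)(y_j-G_j(m))]|\le\theta\eta_\ell\sup|g|$. Together these imply
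\begin{equation}\label{eq:identity}
\Bigl|\Ex\bigl[(g(y)-g(m))(y_j-m_j)\bigr]-\eta_\ell\,\Ex[g(y)D_j(m)]\Bigr|\le\theta\eta_\ell\sup|g|.
\end{equation}
For (a), take $g(z)=z_j$. This gives $\Ex(y_j-m_j)^2\le(8+2\theta)\eta_\ell$.

For (b), part (a) and $\eta_{\ell-1}=\theta^2\eta_\ell$ give
\[
\Ex(w(y)-w(m))^2\le9\Lambda^2N\theta^2\eta_\ell.
\]
Take $g=w$. By Cauchy--Schwarz, the first expectation in \eqref{eq:identity} has magnitude at most $9\Lambda\sqrt N\theta\eta_\ell$. Thus $|\Ex[w(y)D_j(m)]|\le9\Lambda\sqrt N\theta+\theta$. Replacing $w(y)$ by $w(m)$ adds at most $3\Lambda\sqrt N\theta$.

For (c), apply \eqref{eq:identity} to the register. The first expectation is nonnegative by monotonicity, so $\Ex[g(y^0)D^0(m)]\ge-3\theta$. Replacing $g(y^0)$ by $g(m^0)$ costs at most $4\cdot3\sqrt{\eta_0}\le12\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
Let $\Lambda=1/\Delta+2dn/\gamma$, and choose $\theta_0$ so that
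\begin{equation}\label{eq:theta}
13d\Lambda N\theta_0\le\gamma,\qquad15\theta_0\le\delta\kappa\Delta^2,\qquad18N\theta_0^2\le\delta\min(\rho,\Delta)^2.
\end{equation}
Write $r=m^0$. We show that $r$ is rarely far above $s^*$, and that it is rarely far below $s^*$ while all copies are unsolved.

\medskip\noindent\emph{Step 1: the mediator must guess $c^*$.}
Define weights
\[
w_0(m)=\sat\Bigl(\frac{s^*-r}{\Delta}-1\Bigr),\qquad
w_\ell(m)=w_{\ell-1}(m)\,\sat\Bigl(\frac{\psi_\ell(m^\ell)}{\gamma}-1\Bigr).
\]
Each $w_\ell$ is $\Lambda$-Lipschitz and depends only on blocks $0,\dots,\ell$. Let $\pi_\ell=\Ex[w_\ell(m)\one\{m\in E_\ell\}]$. Informally, this is the probability that the register is too low, the first $\ell$ bits of $c^*$ have been guessed, and the remaining copies are unsolved.

Fix $\ell\ge1$, and let $a=(-1)^{c_\ell^*}a(c_1^*\cdots c_{\ell-1}^*)$. By Lemma~\ref{lem:balance}(b), \eqref{eq:lambda} and \eqref{eq:theta},
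\[
\Ex[w_{\ell-1}\lambda_\ell\,\psi_\ell(m^\ell)]
=\bigl\langle a,\Ex[w_{\ell-1}D^\ell]\bigr\rangle+\beta\,\Ex\bigl[w_{\ell-1}\lambda_\ell\|R(m^\ell)\|\bigr]
\ge-\gamma+\beta\rho\,\pi_{\ell-1}.
\]
On the other hand, $\psi_\ell\le2\gamma+2d\sat(\psi_\ell/\gamma-1)$ on $Z$, and $\lambda_\ell$ vanishes outside $E_\ell$. The same expectation is therefore at most $2\gamma+2d\pi_\ell$. It follows that $\pi_{\ell-1}\le\frac B2\pi_\ell+\frac{3B}4\gamma$. Since $B\ge4$, we get $\pi_{\ell-1}+\gamma\le B(\pi_\ell+\gamma)$, and hence
\begin{equation}\label{eq:guess}
\pi_0\le B^n(\pi_n+\gamma).
\end{equation}

\noindent\emph{Step 2: a correct guess pulls the register up.}
Apply Lemma~\ref{lem:balance}(c) with $g(r)=r-s^*$. This gives
\[
\Ex\bigl[(s^*-r)(s(m)-r)_+\bigr]\le\kappa\,\Ex[(s^*-r)r]+15\theta\le2\kappa.
\]
The integrand on the left is nonnegative, because $s(m)\le s^*$. If $w_n(m)>0$, then $r<s^*-\Delta$, and $s(m)=s^*$ by Lemma~\ref{lem:score}. The integrand is then at least $\Delta^2$. Thus $\pi_n\le2\kappa/\Delta^2=2\gamma$, and \eqref{eq:guess} yields
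\begin{equation}\label{eq:low}
\Pr[r\le s^*-2\Delta\text{ and }m\in E_0]\le\pi_0\le3\gamma B^n=\delta/4.
\end{equation}

\noindent\emph{Step 3: the register does not overshoot.}
If $r>s^*$, then $D^0(m)=-\kappa r\le-\kappa(r-s^*)$. Lemma~\ref{lem:balance}(c) with $g(r)=(r-s^*)_+$ therefore gives $\kappa\,\Ex(r-s^*)_+^2\le15\theta$. By Markov's inequality and \eqref{eq:theta},
\begin{equation}\label{eq:high}
\Pr[r\ge s^*+2\Delta]\le\delta/4.
\end{equation}

By \eqref{eq:low} and \eqref{eq:high}, with probability at least $1-\delta/2$ either some copy has $\|R(m^\ell)\|\le2\rho$, or $|m^0-s^*|<2\Delta$. By Lemma~\ref{lem:balance}(a) and \eqref{eq:theta}, we have $\|y-m\|\le\min(\rho,\Delta)$ with probability at least $1-\delta/2$. These two events together imply \eqref{eq:success}.
\end{proof}

\begin{remark}
The test functions in this proof depend on the unknown string $c^*$. This explains why the theorem is compatible with the algorithms of \citet{FP24} and \citet{Zhang25}, which protect against a low-dimensional family of deviations specified in advance. A correlated equilibrium must also withstand deviations that nobody knows how to find.
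\end{remark}

\section{Hardness of sampling correlated equilibria}\label{sec:games}

It remains to build games in which every $\epsilon$-CE tracks $G$. We use the fact that the labels of a near-optimal strategy in a decision graph approximate the derivatives of its value function.

\begin{lemma}\label{lem:slope}
Let $\widetilde H(v)=\max_p\langle x(p),v\rangle+c(p)$, and suppose that $p$ attains $\widetilde H(v)-e$ at $v$. Let $\mathbf e_j$ be a coordinate vector and $\tau>0$. Suppose that $|\widetilde H-H|\le\xi$ at $v$ and $v\pm\tau\mathbf e_j$, and that
\[
|H(v+t\mathbf e_j)-H(v)-tg|\le2t^2+\zeta|t|\qquad\text{for }t=\pm\tau.
\]
Then $|x_j(p)-g|\le2\tau+\zeta+(e+2\xi)/\tau$.
\end{lemma}
\begin{proof}
The strategy $p$ is also available at $v+t\mathbf e_j$, so
\[
tx_j(p)\le\widetilde H(v+t\mathbf e_j)-\widetilde H(v)+e\le tg+2t^2+\zeta|t|+e+2\xi.
\]
Apply this with both signs of $t$.
\end{proof}

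\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta\le\theta_0$ of polynomial bit length, subject to one more upper bound in the identical-interest case below. Set
\[
\eta=\theta^2,\qquad\tau=\theta\eta_0/16,\qquad\epsilon=\xi=\tau^2/3.
\]
When the regret $e$ in Lemma~\ref{lem:slope} has expectation at most $\epsilon$, the expected error in that lemma is at most $3\tau+\zeta$.

\medskip\noindent\emph{The second player.}
The function $H_2(v)=\sum_{j=1}^N4\hub(v_j/2)$ is realizable on $\bbR^N$, and $\nabla H_2=\clip_2$. Approximate it within $\xi$, and let Lemma~\ref{lem:graph} supply the decision graph of player~2, with labels $(y,c_2)$. For each strategy $p_2$, the affine function $\langle y(p_2),\cdot\rangle+c_2(p_2)$ is at most $H_2+\xi$ on all of $\bbR^N$. Hence $y(p_2)\in\cZ$.

The graph of player~1 will have labels that include a vector $x\in\bbR^N$. Up to a term that depends only on $p_1$, the utility of player~2 will be
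\[
u_2=\langle x(p_1),y(p_2)\rangle+c_2(p_2).
\]
Fix an $\epsilon$-CE and let $\cF_i$ be generated by $p_i$. Write $x=x(p_1)$, $y=y(p_2)$ and $m=\Ex[y\mid\cF_1]$. Lemma~\ref{lem:slope} gives $\Ex|y_j-\clip_2\Ex[x_j\mid\cF_2]|\le3\tau$. We will design the first player so that
\begin{equation}\label{eq:first}
\Ex|x_j-G_j(m)|\le\theta\eta_\ell/2\qquad\text{for all }j\text{ in block }\ell.
\end{equation}
The map $\clip_2$ is nonexpansive and fixes $\Ex[G(m)\mid\cF_2]\in\cZ$. Thus \eqref{eq:first} implies
\[
\Ex\bigl|y_j-\Ex[G_j(m)\mid\cF_2]\bigr|\le3\tau+\theta\eta_\ell/2\le\theta\eta_\ell,
\]
so that $y$ tracks $G$ and Theorem~\ref{thm:framework} applies.

\medskip\noindent\emph{The first player, for nonsymmetric $M$.}
Here $f=0$, so $D^0$, $R$ and $\lambda_\ell$ have linear circuits. The products $\lambda_\ell R_j$ can be approximated using Lemma~\ref{lem:circuits} and the identity
\[
ab=2\hub\bigl(\tfrac{a+b}2\bigr)-2\hub\bigl(\tfrac{a-b}2\bigr)\qquad(|a|,|b|\le1).
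\]
We obtain a linear circuit $\widetilde G$ of polynomial size that is within $\tau$ of $G$ on $\cZ$. Write $\widetilde G_j/4=P_j-Q_j$ with convex circuits $P_j,Q_j$. Introduce an auxiliary variable $v\in\bbR^N$, and let
\[
H_1(m,v)=4\sum_j\Bigl[\hub\bigl(v_j+\widetilde G_j(m)/4\bigr)+P_j(m)+Q_j(m)\Bigr].
\]
This function is realizable, by Lemma~\ref{lem:circuits}(b) applied to $P_j+v_j/2$ and $Q_j-v_j/2$. Approximate it within $\xi$ and take the corresponding decision graph. Denote its labels by $(x',x,c_1)$, where $x'$ multiplies $m$ and $x$ multiplies $v$. Set
\[
u_1=\langle x'(p_1),y(p_2)\rangle+c_1(p_1).
\]
Given its recommendation, player~1 faces the optimization problem at $(m,0)$. There the derivative of $H_1$ in $v_j$ is $\widetilde G_j(m)$, and the Taylor remainder is at most $2t^2$. Lemma~\ref{lem:slope} gives $\Ex|x_j-G_j(m)|\le4\tau$, which proves \eqref{eq:first}.

\medskip\noindent\emph{The first player, for symmetric $M$.}
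We construct functions $U_0,\dots,U_n$ on $[-3,3]^N$, independent of $\theta$, with three properties:
\begin{enumerate}
\item[(i)] $U_\ell$ depends only on blocks $\ell,\dots,n$;
\item[(ii)] its gradient with respect to $m^\ell$ is $D^\ell$;
\item[(iii)] $U_\ell+2\|m^\ell\|_2^2$ is realizable.
\end{enumerate}

For the register $r=m^0$, write $s=P_s-Q_s$ by Lemma~\ref{lem:circuits}(a), let $W_0=P_s+Q_s$, and set
\[
U_0=\tfrac12(r+s)^2+\tfrac12(r-s)_+^2-(1+\kappa/2)r^2+8W_0.
\]
Its derivative in $r$ is $(s-r)+(r-s)_+-\kappa r=D^0$. By \eqref{eq:half}, the function $U_0+(1+\kappa/2)r^2$ is the sum of
\[
16\hub\bigl(\tfrac{r+s}4\bigr)+4W_0,\qquad4\hub\bigl(\tfrac{r-s}2-1\bigr)+2W_0,\qquad2r+4Q_s-2.
\]
The last term is a convex circuit. The first two are realizable by Lemma~\ref{lem:circuits}(b): add half of the affine part of the argument to $P$ and subtract half from $Q$. This proves (iii).

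For $\ell\ge1$, first observe that $\|z\|_2^2\pm f(z)$ is realizable on $[-3,3]^d$. Indeed, by diagonal dominance, $\frac12\|z\|_2^2\pm\frac\alpha8z^\top Mz$ is a nonnegative combination of the squares $z_j^2$ and $(z_j\pm z_k)^2$. The other nonlinear terms are, for the two signs respectively,
\[
\tfrac14z_j^2+\tfrac12\hub(z_j)\qquad\text{and}\qquad\tfrac12z_j^2+\tfrac14(z_j-1)_+^2+\tfrac14(-z_j-1)_+^2.
\]
Now write $k_\ell=P_\ell-Q_\ell$, with convex circuits in the blocks after $\ell$. Put $g=f(m^\ell)+k_\ell(m)$ and
\[
U_\ell=\tfrac12\bigl(\hub(g)+g\bigr)+P_\ell+Q_\ell.
\]
Properties (i) and (ii) follow from $\nabla f=R$ and the definition of $\lambda_\ell$. For (iii), the functions
\[
P=P_\ell+\tfrac12\bigl(\|m^\ell\|_2^2+f(m^\ell)\bigr),\qquad Q=Q_\ell+\tfrac12\bigl(\|m^\ell\|_2^2-f(m^\ell)\bigr)
\]
are realizable, and $U_\ell+\|m^\ell\|_2^2=\frac12[\hub(P-Q)+P+Q]+P$.

It follows that
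\[
H_1(m)=\tfrac12\|m\|_2^2+\sum_{\ell=0}^n\eta_\ell U_\ell(m)
\]
is realizable on $[-3,3]^N$, since $2\eta_\ell\le1/2$. Approximate it within $\xi$ and take the corresponding decision graph, with labels $(x,c_1)$. Give both players the utility
\[
u=\langle x(p_1),y(p_2)\rangle+c_1(p_1)+c_2(p_2).
\]
From the circuits we can compute a bound $L=2^{\poly}$ on the Lipschitz constants of all $U_\ell$ and $D^\ell$. It does not depend on $\theta$, so we may require $\theta\le1/(8L)$. Let $m\in\cZ$, let $j$ be in block $\ell$, and let $|t|\le\tau$. By (i), the functions $U_k$ with $k>\ell$ do not depend on $m_j$. By (ii), and since $\sum_{k<\ell}\eta_k\le2\theta^2\eta_\ell$,
\[
|H_1(m+t\mathbf e_j)-H_1(m)-tG_j(m)|\le\bigl(\tfrac12+\eta_\ell L\bigr)t^2+2L\theta^2\eta_\ell|t|\le2t^2+\tfrac14\theta\eta_\ell|t|.
\]
Lemma~\ref{lem:slope} gives $\Ex|x_j-G_j(m)|\le3\tau+\theta\eta_\ell/4$, which proves \eqref{eq:first}.

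\medskip
In both cases the construction takes polynomial time, so the utilities are bounded by a number of polynomial bit length. Dividing them and $\epsilon$ by this number completes the proof.
\end{proof}

We can now answer the question from the introduction. We say that a search problem is solvable in randomized polynomial time if a polynomial-time algorithm outputs a solution with probability at least $1/2$.

\begin{corollary}[Complexity of CE schemes]\label{cor:scheme}
Two-player polyhedral games have a polynomial CE scheme if and only if every problem in PPAD is solvable in randomized polynomial time. Two-player identical-interest polyhedral games have one if and only if every problem in CLS is.
\end{corollary}
\begin{proof}
Given a scheme, run it once on the game of Theorem~\ref{thm:main} with $\delta=1/2$, and decode the output.

Conversely, consider the map that moves each player's strategy by its utility gradient and projects it back onto its polytope. This map is Lipschitz and computable in polynomial time, and a point that it moves by at most a suitable $2^{-\poly}$ is an $\epsilon/2$-Nash equilibrium. Finding such a point is in PPAD \citep{EY10}. With identical interests the map is projected gradient ascent on a polynomial, and the problem is in CLS \citep{FGHS23}.

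Solutions can be verified, so repetition makes the failure probability exponentially small. Decompose each equilibrium strategy into vertices \citep[Theorem~6.5.11]{GLS93} and sample the two vertices independently. With polynomially many random bits, the output is within total variation distance $\epsilon/8$ of a mixture of $\epsilon/2$-Nash equilibria. It is therefore an $\epsilon$-CE.
\end{proof}

The hardness direction tolerates much weaker samplers. With $\delta$ exponentially small, it suffices to sample the second player's recommendation from a distribution within total variation distance $1-1/\poly$ of its marginal in some $\epsilon$-CE. If an algorithm lists the support explicitly, we can decode every listed strategy, and the reduction is deterministic.

The identical-interest result has a routing interpretation. In a congestion game on an acyclic network with chance nodes, each player chooses a policy leading from its source to a sink, without observing the other player. It pays the expected total delay of its edges, and the delay of an edge is a nondecreasing function of the number of its users.

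\begin{corollary}[Congestion games with chance nodes]\label{cor:routing}
The CLS part of Theorem~\ref{thm:main} holds for two-player congestion games on acyclic networks with chance nodes.
\end{corollary}
\begin{proof}
Let $T_1,T_2$ be the terminal sets of the two decision graphs, and let $U(a,b)\in[-1,1]$ be the common payoff at terminals $a,b$. Take the disjoint union of the graphs. For each pair $(a,b)\in T_1\times T_2$, add a node with a single edge to a common sink. This edge has delay $0$ with one user and $1-U(a,b)$ with two. All other delays are zero. From $a\in T_1$, chance moves to a uniformly random pair $(a,\cdot)$, and similarly from $b\in T_2$. Each player's expected delay is then $(1-u)/(|T_1||T_2|)$. Divide $\epsilon$ by $|T_1||T_2|$, and rescale if necessary.
\end{proof}

Finally, the hardness does not require complicated strategy sets if utilities may be quadratic. In the next theorem the players evaluate the circuit for $D$ jointly, one gate at a time.

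\begin{theorem}[Quadratic games]\label{thm:quadratic}
The PPAD part of Theorem~\ref{thm:main} holds for two-player games on cubes $[-2,2]^{k_1}$ and $[-2,2]^{k_2}$ whose utilities, before normalization, have the form
\[
u_1(p,q)=\langle p,Aq+b\rangle-\tfrac12\|p\|_2^2,\qquad u_2(p,q)=\langle q,A'p+b'\rangle-\tfrac12\|q\|_2^2.
\]
\end{theorem}
\begin{proof}
Such a game assigns to each coordinate a \emph{target}, which is an affine function of the opponent's strategy. The best response is $\clip_2$ of the conditional expectation of the target. By strong concavity, in an $\epsilon$-CE each coordinate is within $e=\sqrt{2\epsilon}$ of this best response in $L^2$.

Section~\ref{sec:framework} uses only $|f|\le2d$, so we may take $f=0$. Let $\theta=\theta_0$. As above, approximate $D$ by a linear circuit. After rescaling its gates, we can write it on $\cZ$ as
\[
g_i(m)=\clip_2l_i\bigl(m,g_1(m),\dots,g_{i-1}(m)\bigr)\qquad(i=1,\dots,k),
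\]
where the $l_i$ are affine and each coordinate $j$ has an output gate $o(j)$ with $|2g_{o(j)}-D_j|\le\theta/4$. Let $L\ge1$ bound the coefficients of the $l_i$ and the Lipschitz constants of the $g_i$. Put $\chi=3L\sqrt{N\eta}$, and choose $\eta\le\theta^2$ so that $4\chi(1+L)^k\le\theta/8$. Choose $\epsilon$ so that $e=\theta\eta_0/4$. These parameters have polynomial bit length.

Player~1 chooses $(x,x')$ and player~2 chooses $(y,y')$, both in $\cZ\times[-2,2]^k$. For $j$ in block $\ell$ and $i\le k$, the targets are
\[
x_j:\ y_j+2\eta_\ell y'_{o(j)},\qquad x'_i:\ l_i(y,y'_1,\dots,y'_{i-1}),\qquad y_j:\ x_j,\qquad y'_i:\ x'_i.
\]
Fix an $\epsilon$-CE, and define $\cF_1,\cF_2$ and $m$ as before. Then
\[
\Ex(y_j-m_j)^2=\Ex[y_j(y_j-x_j)]+\Ex[y_j(x_j-m_j)]\le2e+2(4\eta+e)\le9\eta.
\]
Hence $\|g_i(y)-g_i(m)\|_{L^2}\le\chi$ for all $i$.

Let $\omega_i=\|y'_i-g_i(m)\|_{L^2}$. Conditional expectation and clipping are nonexpansive in $L^2$. Since $g_i(m)$ is $\cF_1$-measurable and $g_i(y)$ is $\cF_2$-measurable,
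\[
\|x'_i-g_i(m)\|_{L^2}\le e+L\sum_{i'<i}\omega_{i'},\qquad
\|y'_i-g_i(y)\|_{L^2}\le e+\|x'_i-g_i(y)\|_{L^2}.
\]
As $e\le\chi$, these give $\omega_i\le4\chi+L\sum_{i'<i}\omega_{i'}$. By induction, $\omega_i\le4\chi(1+L)^{i-1}\le\theta/8$. It follows that $\Ex|x_j-G_j(m)|\le e+\theta\eta_\ell/2$, and therefore
\[
\Ex\bigl|y_j-\Ex[G_j(m)\mid\cF_2]\bigr|\le2e+\theta\eta_\ell/2\le\theta\eta_\ell.
\]
Thus $y$ tracks $G$, and Theorem~\ref{thm:framework} applies.
\end{proof}

\begin{remark}[Bayesian games]
These quadratic games arise from Bayesian games with two actions and independent types. Let a player's type be a uniform coordinate index $j$ together with a uniform shock $t\in[-2,2]$, and let its action be $a\in\{-2,2\}$. Pay player~1 the amount $a(k_2A_{jj'}a'+b_j-t)$, where $j'$ and $a'$ are the opponent's index and action. Pay player~2 analogously.

Among plans with $\Ex[a\mid j]=p_j$, the threshold plan that chooses $a=2$ exactly when $t\le p_j$ minimizes $\Ex[at\mid j]$, with value $p_j^2/2-2$. The opponent is affected only through $p$. So a CE on contingent plans induces a CE of the quadratic game, with the error multiplied by at most $\max(k_1,k_2)$. Sampling such a CE is thus PPAD-hard under any encoding of plans from which $p$ can be computed efficiently.
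\end{remark}

\section{Discussion and Future Work}

We have shown that, in two-player polyhedral games, a mediator that only has to sample has no worst-case advantage over an algorithm for Nash equilibrium. This holds for general-sum games and for identical-interest games. Unless PPAD is tractable, the Ellipsoid Against Hope cannot be extended to all deviations, however its output is represented. The reason is structural: in the games we construct, every correlated equilibrium already contains the answer to the hard problem.

The following questions remain open.
\begin{itemize}
\item Is sampling PPAD-hard for explicitly listed game trees? Our decision graphs reuse nodes to represent exponentially accurate predictions, and unfolding them takes exponential space. A similar question concerns CLS-hardness for congestion games without chance nodes.
\item Is sampling PPAD-hard at inverse-polynomial accuracy? Our proof relies on events of exponentially small probability, which such an equilibrium may omit.
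\item For which natural families of deviations does the phenomenon first appear? Lemma~\ref{lem:balance} uses $n$ levels of conditioning. A version for polynomial deviations of degree $k$ could show whether the exponential dependence on $k$ in known algorithms is necessary for a centralized mediator.
\end{itemize}

\appendix
\section{Omitted proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:circuits}]
For (a), represent each gate as a difference of two convex gates. Sums and positive scalings act on both parts, and negation swaps them. For maxima, use
\[
\max(P-Q,\,P'-Q')=\max(P+Q',\,P'+Q)-(Q+Q').
\]
Each original gate adds a constant number of new gates.

For (b), the expression $\hub(P-Q)+P+Q$ is $2$-Lipschitz in $(P,Q)$, so we may assume that $P$ and $Q$ are computed exactly. Starting from $V_0^+=2P$ and $V_0^-=2Q$, form the convex gates
\[
V_k^+=\max(V_{k-1}^+,V_{k-1}^-)-\tfrac32\,4^{-k},\qquad V_k^-=\tfrac12(V_{k-1}^++V_{k-1}^-)+\tfrac12\,4^{-k}.
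\]
Let $t=P-Q$, $\sigma_0=t$, $\sigma_k=|\sigma_{k-1}|-2^{-k}$, and $T_k=(t^2-\sigma_k^2)/2$. Then $T_k=T_{k-1}+2^{-k}\sigma_k+\frac124^{-k}$, and induction gives
\[
V_k^\pm=P+Q+T_k\pm2^{-k}\sigma_k.
\]
The circuit outputs
\[
\max\bigl(\tfrac12(V_k^++V_k^-),\ 2P-\tfrac12,\ 2Q-\tfrac12\bigr)=P+Q+\max\bigl(T_k,\ |t|-\tfrac12\bigr).
\]
If $|t|\le1$, then $|\sigma_k|\le2^{-k}$, so the last maximum lies between $\hub(t)-4^{-k}$ and $\hub(t)$. If $|t|\ge1$, then $|\sigma_k|\ge|t|-1$, so $T_k\le|t|-\frac12$ and the maximum equals $\hub(t)$. Thus $k=O(\log(1/\xi))$ suffices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
List the gates as $g_1,\dots,g_k$ in topological order, with output $g_k$. Let $T\ge2$ be an integer that bounds the sum of the coefficients of every combination gate. We create a node $v_i$ whose optimal value is $T^{k-i}g_i$.

An affine input becomes a terminal labelled by the coefficients of $T^{k-i}g_i$. A gate $g_i=\sum_ja_jg_j$ becomes a chance node. It moves to $v_j$ with probability $a_jT^{j-i}$, and with the remaining probability to a terminal labelled zero. A maximum gate becomes a decision node with one action for each argument $g_j$. That action leads to $v_j$ with probability $T^{j-i}$, and otherwise to the zero terminal. Backward induction gives the claimed values, and $v_k$ is the root.
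\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:R}]
The map $F$ is $\frac12$-Lipschitz and has norm at most $1$ on $Z$. The map $z\mapsto z-\clip z$ is $1$-Lipschitz and also has norm at most $1$ on $Z$. This gives the two bounds on $R$.

If $z_j\ge3/2$, then $R_j(z)\le\alpha/4-1/4\le0$, and symmetrically if $z_j\le-3/2$. Hence $z+tR(z)\in Z$ for $0\le t\le1/2$. Brouwer's theorem applied to $z\mapsto z+R(z)/2$ gives a zero of $R$.

Finally, suppose that $\|R(z)\|\le3\rho=\alpha^2/8$, and let $\bar z=\clip z$. Then
\[
\|z-\bar z\|\le2(\alpha/4+\alpha^2/8)\le\alpha,\qquad\text{so}\qquad\|F(\bar z)-F(z)\|\le\alpha/2.
\]
If $\bar z_j<1$, then $z_j\le\bar z_j$, so $\frac\alpha4F_j(z)\le R_j(z)\le\alpha^2/8$. Thus $F_j(z)\le\alpha/2$ and $F_j(\bar z)\le\alpha$. The other implication in \eqref{eq:vi} is symmetric.
\end{proof}

\end{document}
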